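\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[unicode]{hyperref}

\let\le\leqslant
\let\ge\geqslant
\let\eps\varepsilon
\let\wh\widehat
\renewcommand{\d}{{\mathrm d}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Alg}{\mathbb A}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\ee}{{\mathbf e}}

\begin{document}

\title{Irrationality of almost all gamma values}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that at most $n^{o(1)}$ of the numbers $\Gamma(a/n)$, where $0<a<n$, are rational, or algebraic of bounded degree.
This comes from an estimate for balanced products of any fixed number of gamma values:
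at the points of denominator up to $B$, they are irrational with only $(\log B)^{O(1)}$ exceptions.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Lindemann's theorem makes $\Gamma(1/2)=\sqrt\pi$ transcendental, and Chudnovsky's work \cite{Ch84} of the 1970s does the same for $\Gamma(a/n)$ with $n=3,4,6$ and $0<a<n$.
One expects this of Euler's gamma function at every non-integral rational point.
More generally, a conjecture of Rohrlich \cite{La78,Wa06} predicts that a product of powers of such values and of $\pi$ is algebraic only when the functional equations of $\Gamma$ force it to be.
Yet even the irrationality of $\Gamma(1/5)$ is a long-standing problem.

It is then natural to ask how many of the numbers $\Gamma(1/n),\dots,\Gamma((n-1)/n)$ can be rational.
By the reflection formula, no more than half of them are algebraic.
A much better answer can be read off from the theory of abelian integrals, which began with Schneider's theorem on beta values \cite{Sc41}.
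Wolfart and W\"ustholz \cite{WW85} determined when the quotient of two beta values is algebraic.
For prime $n$, their result and that of Koblitz and Rohrlich \cite{KR78} imply that the residues $a$ with $\Gamma(a/n)$ algebraic have distinct pairwise sums modulo~$n$, so there are $O(\sqrt n)$ of them.
This argument stops at the square root, because coincidences between longer sums lead to non-linear relations between periods.
In another direction, Besson \cite{Be14} and Boxall and Jones \cite{BJ15}, following Masser \cite{Ma11}, bound the number of rational points on the graph of $\Gamma$.
Their bounds grow with the height of the value $\Gamma(x)$ and therefore do not imply irrationality.
(The recent preprint \cite{JAI26} deduces algebraic independence statements for gamma values from external inputs that we have not verified. We do not use it, and our comparisons are with published results.)

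Our aim is to replace the square root by an arbitrarily small power of~$n$.
Write $\Alg_D$ for the set of algebraic numbers of degree at most~$D$.
We prove that \emph{for every integer $d\ge1$ there is a constant $\kappa(d)$ such that}
\begin{equation}
\#\{0<a<n:\omega\,\Gamma(a/n)\in\Alg_D\}\le n^{1/d}(2D\log n)^{\kappa(d)}
\label{single}
\end{equation}
\emph{for all integers $n\ge3$, $D\ge1$ and all $\omega\in\CC^\times$.}
In particular, all but $n^{o(1)}$ of the values $\Gamma(a/n)$ are irrational.

The estimate comes from a much sharper one for products.
Fix signs $\eps_1,\dots,\eps_d\in\{\pm1\}$ and put
\[
\Phi(x)=\Gamma(x_1)^{\eps_1}\dotsb\Gamma(x_d)^{\eps_d}.
\]
Call a rational point $x\in(0,1)^d$ \emph{degenerate} if $\Phi(x+tm)$ is a rational function of $t$ for some nonzero $m\in\Z^d$.
This happens, for example, when a factor in the numerator cancels one in the denominator.
If all the signs are $+1$, there are no degenerate points, since $\Phi(x+tm)$ then has infinitely many poles.
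Let $\den x$ stand for the least common denominator of the coordinates of~$x$.
Given $c\in\Q$ and $\omega\in\CC^\times$, denote by $\cE$ the set of non-degenerate rational points $x\in(0,1)^d$ with
\[
\den x\le B,\qquad \eps_1x_1+\dots+\eps_dx_d\equiv c\pmod 1,\qquad \omega\,\Phi(x)\in\Alg_D.
\]
Our main result is that, \emph{for all $B\ge3$ and $D\ge1$, and uniformly in the signs, $c$ and $\omega$,}
\begin{equation}
\#\cE\le(2D\log B)^{\kappa(d)}.
\label{main}
\end{equation}
No condition is put on the heights of the algebraic numbers.
Taking $c=0$ we settle, for almost all denominators, the irrationality problem for balanced products of a given length:
apart from $(\log B)^{O(1)}$ integers $n\le B$, \emph{every} product $\Gamma(a_1/n)\dotsb\Gamma(a_d/n)$ with $0<a_i<n$, $\gcd(a_1,\dots,a_d,n)=1$ and $n\mid a_1+\dots+a_d$ is irrational.
We do not prove the irrationality of any value named in advance.

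The paper is organised as follows.
In Section~\ref{sec:prod} we place the points of $\cE$ in multi-parameter families of gamma products, and in Section~\ref{sec:arith} we work out the arithmetic of integer shifts of the parameters.
Section~\ref{sec:int} treats entire functions that vanish on a piece of a periodic set.
These ingredients meet in Section~\ref{sec:aux}, where Schneider's method \cite{Sc49} puts the exceptional parameters on a hypersurface of small degree in a torus.
This conclusion is a counterpart, for difference equations, of Bombieri's theorem \cite{Bo70}.
Section~\ref{sec:group} uses torsion cosets to lower the dimension and completes the proof of~\eqref{main}.
Finally, in Section~\ref{sec:ex} we deduce \eqref{single} and a result on infinite products of rational functions.

Throughout, $\ee(x)=e^{2\pi ix}$ and $|z|$ is the Euclidean norm.
The constants $C_0,C_1,\dots$, as well as those implied by $O(\,\cdot\,)$ and $\ll$, depend on $d$ only.

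\section{Products of gamma functions}
\label{sec:prod}

Let $M$ be a $d\times r$ integer matrix whose columns form part of a basis of $\Z^d$ and whose rows $m_1,\dots,m_d$ satisfy the \emph{balancing condition}
\begin{equation}
\eps_1m_1+\dots+\eps_dm_d=0.
\label{bal}
\end{equation}
By a \emph{family} of dimension $r$ we mean a set $x^0+M\R^r+\Z^d$.
We say that it has \emph{size} $H$, for an integer $H\ge1$, if the $\ell^1$-norm of each row $m_i$ is at most~$H$.
The solutions of $\sum_i\eps_ix_i\equiv c\pmod1$ form a family of dimension $d-1$ and size~$d$:
take the columns $\eps_je_j-\eps_de_d$ for $j<d$, where $e_1,\dots,e_d$ is the standard basis.

From now until the end of Section~\ref{sec:aux} we fix a family of dimension $r\ge1$ and size $H$ that meets $\cE$, and we choose its base point $x^0$ in~$\cE$. Define
\begin{gather*}
\lambda_i(z)=x_i^0+m_i\cdot z,\qquad
f(z)=\omega\prod_{i=1}^d\Gamma(\lambda_i(z))^{\eps_i}
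\quad\text{for}\; z\in\CC^r,
\\
S=\{s\in[0,1)^r:x^0+Ms\in\cE+\Z^d\}.
\end{gather*}
The matrix $M$ has an integer left inverse.
Therefore $S$ is in bijection with the set of points of $\cE$ in the family, and each $s\in S$ is rational with $\den s\le B^2$.
The numbers $\lambda_i(s)$ are non-integers with a common denominator at most~$B$.
Shifting them by integers multiplies the gamma product by a nonzero rational number, hence
\[
\alpha_s=f(s)\in\Alg_D\setminus\{0\}\quad\text{for}\; s\in S.
\]

\emph{The function $f$ is transcendental over $\CC(z)$.}
Indeed, assume that $\sum_lP_l(z)f(z)^l=0$ with polynomials $P_l$ not all zero.
Choose integers $k_2,\dots,k_r$ for which the polynomials $P_l(t,k_2,\dots,k_r)$ are not all zero.
Then $f(t,k_2,\dots,k_r)$ is algebraic over $\CC(t)$ and meromorphic in the plane, so it is rational.
It differs from $f(t,0,\dots,0)$ by a factor in $\CC(t)^\times$.
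Thus $\Phi(x^0+tm)$ is rational for the first column $m$ of~$M$, although $x^0$ is non-degenerate.

To estimate the growth of $f$, put $\mu_i=1-\lambda_i$ if $\eps_i=1$, and $\mu_i=\lambda_i$ if $\eps_i=-1$.
By the reflection formula,
\[
f(z)=\omega\,\frac{G(z)}{g(z)},
\quad\text{where}\quad
G(z)=\prod_{i=1}^d\frac1{\Gamma(\mu_i(z))},\quad
g(z)=\prod_{i:\,\eps_i=1}\frac{\sin\pi\lambda_i(z)}\pi.
\]
Both $G$ and $g$ are entire, and $|g(s+k)|=|g(s)|\ne0$ for $s\in S$ and $k\in\Z^r$.
Stirling's formula for $\Re w\ge1/2$, combined with the reflection formula for $\Re w<1/2$, gives
\[
\log\frac1{|\Gamma(w)|}\le-\Re w\cdot\log(2+|w|)+O(1+|w|)
\quad\text{for}\; w\in\CC.
\]
Set $R=3+H|z|$, so that $2+|\mu_i(z)|\le R$.
By \eqref{bal} the sum $\sum_i\mu_i(z)$ equals the positive constant $\sum_i\mu_i(0)$. Consequently,
\[
-\sum_{i=1}^d\Re\mu_i\cdot\log(2+|\mu_i|)
\le\sum_{i=1}^d\Re\mu_i\cdot\log\frac R{2+|\mu_i|}\le dR.
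\]
The estimate for $g$ being immediate, we arrive at
\begin{equation}
\max\{|G(z)|,|g(z)|\}\le e^{C_1H(1+|z|)}
\quad\text{for}\; z\in\CC^r.
\label{growth}
\end{equation}

\section{Arithmetic of shifts}
\label{sec:arith}

The simplest case already shows why products are easier to handle than single values.
For a rational $x\in(0,1)$ and a positive integer $k$, the number $\Gamma(x+k)/\Gamma(x)=(x)_k$ contains a small prime $p\nmid\den x$ to the power of about $k/(p-1)$.
Its logarithmic height is therefore of order $k\log k$.
In a quotient $(x)_k/(x')_k$ these main terms cancel, as they do in Landau's treatment of factorial ratios \cite{La00}, and the height is only linear in~$k$.
We need this cancellation for a general family, with the dependence on $B$ and $H$ made explicit.

Let $K\ge1$ be an integer. Take $y=s+k$ with $s\in S$, $k\in\Z^r$ and $|y|\le K$, and put
\[
\rho(y)=\frac{f(y)}{f(s)}\in\Q^\times,\qquad k_i^*=m_i\cdot k,\qquad N=2HK.
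\]
Then $|k_i^*|\le N$ and $|\lambda_i(s)|\le N$, while $\sum_i\eps_ik_i^*=0$ by~\eqref{bal}.
Write $\lambda_i(s)=a_i/q$ with integers $a_i$ and $1\le q\le B$.
Let $\Pi_i$ be the product of the numbers $|a_i+ql|$ over $0\le l<k_i^*$ if $k_i^*\ge0$, and over $k_i^*\le l<0$ otherwise.
It has $|k_i^*|$ factors, each a positive integer not exceeding $2qN$.
The powers of $q$ cancel in $\rho(y)$, so that
\[
\rho(y)=\pm\prod_{i=1}^d\Pi_i^{\,\eps_i\sgn k_i^*}.
\]

For a prime power $\varpi$, let $n_i(\varpi)$ count the factors of $\Pi_i$ divisible by~$\varpi$.
Thus $\log\Pi_i=\sum_\varpi\Lambda(\varpi)n_i(\varpi)$, where $\Lambda$ is von Mangoldt's function.
Call $\varpi$ \emph{regular} if $\varpi\le N$ and $\gcd(\varpi,q)=1$.
For regular $\varpi$ the count $n_i(\varpi)$ differs from $|k_i^*|/\varpi$ by less than~$1$, hence
\begin{equation}
\biggl|\sum_{i=1}^d\eps_i\sgn k_i^*\cdot n_i(\varpi)\biggr|\le d.
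\label{reg}
\end{equation}
The estimates of Chebyshev and Mertens, together with $\sum_{p\mid q}(\log p)/(p-1)\le\log q$, imply that
\[
\sum_{\varpi\text{ regular}}\Lambda(\varpi)\ll N
\quad\text{and}\quad
\sum_{\varpi\text{ regular}}\frac{\Lambda(\varpi)}\varpi\ge\log N-\log q-O(1).
\]
This leaves little room for the other prime powers:
\begin{align}
\sum_{\varpi\text{ not regular}}\Lambda(\varpi)n_i(\varpi)
&\le|k_i^*|\log(2qN)-|k_i^*|(\log N-\log q)+O(N)
\nonumber\\
&\ll N\log B.
\label{irreg}
\end{align}
Using \eqref{reg} for regular prime powers and \eqref{irreg} for the remaining ones, we obtain
\begin{equation}
\sum_p|\ord_p\rho(y)|\log p\ll HK\log B
\quad\text{for}\; y\in S+\Z^r,\; |y|\le K.
\label{height}
\end{equation}
The left-hand side is the logarithm of the product of the numerator and denominator of~$|\rho(y)|$.

Powers of the coordinates of $y$ would bring a factor $\log K$ back into the estimates.
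Following Fel'dman \cite{Fe68}, we use binomial polynomials instead. For an integer $a\ge0$ we have
\begin{equation}
\biggl|\binom wa\biggr|\le2^{|w|+a+1}\quad\text{for}\; w\in\CC,
\qquad
(\den w)^{2a}\binom wa\in\Z\quad\text{for}\; w\in\Q.
\label{binom}
\end{equation}
The inequality follows by comparison with $\binom{\lceil|w|\rceil+a}a$.
As for the inclusion, $\binom wa$ is $p$-integral when $p\nmid\den w$, and for the other primes it suffices to note that $\ord_pa!\le a$.

\section{Interpolation on periodic sets}
\label{sec:int}

Let $T\ge1$ be an integer. A \emph{trigonometric polynomial of degree at most} $T$ is a complex linear combination of the functions $\ee(l\cdot z)$ with $l\in\Z^r\cap[-T,T]^r$.
Call a finite set $S'\subset[0,1)^r$ \emph{$T$-generic} if no such polynomial, other than zero, vanishes on it.
In this section we establish the following property, in which $\theta\in(0,1)$ depends only on~$r$.

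\emph{Let $S'$ be $T$-generic, let $K$ be sufficiently large in terms of $S'$ and $T$, and let $0<\tau\le T$.
Assume that an entire function $F$ satisfies}
\begin{equation}
|F(z)|\le e^{\tau(K+|z|)}\quad\text{for}\; z\in\CC^r
\label{type}
\end{equation}
\emph{and vanishes at all $y\in S'+\Z^r$ with $|y|\le K$. Then}
\begin{equation}
|F(z)|\le e^{(5r\tau-\theta T)K}\quad\text{for}\; |z|\le2K.
\label{small}
\end{equation}
The argument is a form of periodic non-uniform sampling (compare with \cite{Pa77}) with a Gaussian window.

Since evaluation on $S'$ is injective on the trigonometric polynomials of degree at most $T$, there are complex weights $w_s$ such that
\begin{equation}
\sum_{s\in S'}w_s\,\ee(l\cdot s)=
\begin{cases}
1 &\text{if}\; l=0,\\
0 &\text{for all other}\; l\in\Z^r\cap[-T,T]^r.
\end{cases}
\label{weights}
\end{equation}
Put $\sigma=T/K$ and $A=e^{2\tau K}$, and consider
\[
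\varphi(z)=F(z)\,e^{-\pi\sigma(z_1^2+\dots+z_r^2)},
\qquad
\wh\varphi(\xi)=\int_{\R^r}\varphi(x)\,\ee(-\xi\cdot x)\,\d x.
\]
From $\tau|z|\le\frac12\pi\sigma|z|^2+\tau^2/(2\pi\sigma)$ and $\tau\le T$ we get $|F(z)|\le Ae^{\pi\sigma|z|^2/2}$.
This implies that, for $x,\xi\in\R^r$,
\begin{equation}
|\varphi(x)|\le Ae^{-\pi\sigma|x|^2/2}
\quad\text{and}\quad
|\wh\varphi(\xi)|\le A\,(2/\sigma)^{r/2}e^{-\pi|\xi|^2/(2\sigma)};
\label{gauss}
\end{equation}
for the second bound one moves the integration to $\R^r-i\xi/\sigma$.
Poisson summation on each coset $s+\Z^r$, combined with \eqref{weights}, gives
\begin{equation}
\wh\varphi(\xi)
=\sum_{s\in S'}w_s\sum_{y\in s+\Z^r}\varphi(y)\,\ee(-\xi\cdot y)
-\sum_{l\in\Z^r\setminus[-T,T]^r}\wh\varphi(\xi+l)\sum_{s\in S'}w_s\,\ee(l\cdot s).
\label{poisson}
\end{equation}

Assume that $|\xi|\le T/2$. Only the points with $|y|>K$ contribute to the first sum in \eqref{poisson}, and $|\xi+l|\ge T/2$ in the second one.
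For $\beta,X>0$, the sum of $e^{-\beta|v|^2}$ over the points $|v|\ge X$ in any translate of $\Z^r$ is
\[
\ll(1+\beta^{-1/2})^r\,e^{-0.9\beta X^2},
\]
and the same bound holds for the integral over $|v|\ge X$.
In our two sums, $\beta X^2$ equals $\pi TK/2$ and $\pi TK/8$, respectively.
The latter value also occurs when we integrate the second bound in \eqref{gauss} over $|\xi|\ge T/2$.
Notice that $0.9\pi/8>1/3$, and that for fixed $S'$ and $T$ the factors in front of the exponentials, $A$ excepted, grow at most polynomially in~$K$.
Hence, for large $K$,
\[
\sup_{x\in\R^r}|\varphi(x)|\le\int_{\R^r}|\wh\varphi(\xi)|\,\d\xi\le Ae^{-TK/3}.
\]
As $1/3-\pi/16>1/8$, we conclude that
\begin{equation}
|F(x)|\le Ae^{-TK/8}\quad\text{for}\; x\in\R^r,\; |x|\le K/4.
\label{real}
\end{equation}

It remains to spread this smallness to a larger set.
By \eqref{type} and \eqref{real}, the function $e^{-5r\tau K}F(Kz)$ is bounded by $1$ on the polydisc $\max_j|z_j|\le4$, and by $e^{-TK/8}$ on $I^r$, where $I=[-1/(4\sqrt r),1/(4\sqrt r)]$.
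The two-constants theorem provides $\theta_0=\theta_0(r)\in(0,1)$ with the following property:
a holomorphic function of one variable that is bounded by $1$ on the disc $|w|\le4$, and by $\eta\le1$ on~$I$, is bounded by $\eta^{\theta_0}$ on the disc $|w|\le2$.
Applying this to each of the $r$ variables in turn we obtain \eqref{small} with $\theta=\theta_0^r/8$.

\section{The auxiliary function}
\label{sec:aux}

We return to the family of Section~\ref{sec:prod} and set
\begin{equation}
Y=\lceil C_0D\log B\rceil,\qquad L=2D(9Y)^r,\qquad T=YLH,
\label{param}
\end{equation}
where $C_0$ is chosen below.
We claim that \emph{a nonzero trigonometric polynomial of degree at most $T$ vanishes on~$S$.}

Assume the contrary. Then $S$ contains a $T$-generic subset $S'$ with $(2T+1)^r\le(3T)^r$ elements.
Let $K$ be an integer that is sufficiently large in terms of all the data introduced so far, including $\omega$, $S'$, $L$, $T$ and the algebraic numbers~$\alpha_s$.
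It is this freedom that removes the heights of $\alpha_s$ from the final result.
We look for integers $p_{l,a}$, where $0\le l<L$ and $a=(a_1,\dots,a_r)$ with $0\le a_j<LHK$, such that the function
\[
F(z)=g(z)^L\sum_{l,a}p_{l,a}\binom za f(z)^l,
\qquad
\binom za=\binom{z_1}{a_1}\dotsb\binom{z_r}{a_r},
\]
vanishes at all $y\in S'+\Z^r$ with $|y|\le K$.
The function is entire, because $g^Lf^l=\omega^lG^lg^{L-l}$.

For $s\in S'$ and $y\in s+\Z^r$, put $\delta_y=(\den s)^{2rLHK}(\den\rho(y))^L$ and write
\begin{equation}
F(y)=\frac{g(y)^L}{\delta_y}\,Q_y(\alpha_s),
\quad\text{where}\quad
Q_y(X)=\sum_{l,a}p_{l,a}\,\delta_y\binom ya\rho(y)^lX^l.
\label{values}
\end{equation}
By \eqref{height} and \eqref{binom}, the numbers $\delta_y\binom ya\rho(y)^l$ are integers, and
\begin{equation}
\biggl|\delta_y\binom ya\rho(y)^l\biggr|\le e^{C_2LHK'\log B}
\quad\text{for integers}\; K'\ge K \;\text{and}\; |y|\le2K'.
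\label{entries}
\end{equation}
The case $l=0$, $a=0$ bounds $\delta_y$ itself.

Express $1,\alpha_s,\dots,\alpha_s^{L-1}$ in a basis of $\Q(\alpha_s)$ and clear denominators, which introduces factors independent of~$K$.
Each condition $Q_y(\alpha_s)=0$ then becomes at most $D$ linear equations in the $p_{l,a}$ with integer coefficients.
There are at most $D(3T)^r(3K)^r$ equations in total, while by \eqref{param} the number of unknowns is
\[
L(LHK)^r=2D(9TK)^r.
\]
Siegel's lemma gives a nonzero integer solution whose entries do not exceed the number of unknowns times an upper bound for the coefficients.
For large $K$ it satisfies
\begin{equation}
\sum_{l,a}|p_{l,a}|\le e^{2C_2LHK\log B}.
\label{siegel}
\end{equation}
The resulting function $F$ is not identically zero, since $f$ is transcendental over~$\CC(z)$.

Now combine \eqref{siegel} with \eqref{growth}, \eqref{binom} and \eqref{entries}.
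We find a constant $C_3\ge1$, independent of $C_0$, such that
\[
\tau=C_3LH\log B
\]
has two properties for large~$K$.
First, $F$ satisfies \eqref{type}.
Second, if $K'\ge K$ and $|y|\le2K'$, then both $\delta_y$ and the length of $Q_y$ (the sum of the absolute values of its coefficients) are at most $e^{\tau K'}$.
Because $T\ge(C_0/C_3)D\tau$, we can fix $C_0$, in terms of $d$ alone, in such a way that
\begin{equation}
\theta T\ge(5r+D+2)\tau.
\label{choice}
\end{equation}
In particular, $\tau\le T$.

Suppose that $F$ vanishes at the points of $S'+\Z^r$ with $|y|\le K'$, for some integer $K'\ge K$.
By \eqref{small}, applied with $K'$ in place of $K$, and by \eqref{choice},
\begin{equation}
|F(z)|\le e^{-(D+2)\tau K'}\quad\text{for}\; |z|\le2K'.
\label{tiny}
\end{equation}
For $s\in S'$ and $y\in s+\Z^r$ with $|y|\le2K'$, formula \eqref{values} turns this into
\[
|Q_y(\alpha_s)|\le|g(s)|^{-L}e^{-(D+1)\tau K'}.
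\]
On the other hand, $Q_y$ has integer coefficients and degree less than~$L$.
If $Q_y(\alpha_s)\ne0$, then taking the norm from $\Q(\alpha_s)$ to $\Q$ shows that
\[
|Q_y(\alpha_s)|\ge\gamma\,e^{-(D-1)\tau K'},
\]
where $\gamma>0$ depends only on $\alpha_s$ and~$L$.
For large $K$, the two inequalities are incompatible for every $K'\ge K$.
Thus $F$ vanishes at all points of $S'+\Z^r$ with $|y|\le2K'$.

By induction, \eqref{tiny} holds for $K'=K,2K,4K,\dotsc$.
Letting $K'\to\infty$ with $z$ fixed, we see that $F$ is identically zero.
This contradiction proves the claim. We record the size of the degree in \eqref{param}:
\begin{equation}
T\ll HD^{r+2}(\log B)^{r+1}.
\label{degree}
\end{equation}
When $r=1$, a trigonometric polynomial of degree at most $T$ has at most $2T$ zeros modulo~$1$.
A one-dimensional family of size $H$ therefore contains $O(HD^3\log^2B)$ points of~$\cE$.

\section{Descent along torsion cosets}
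\label{sec:group}

For $r\ge2$ we use the fact that the points $(\ee(s_1),\dots,\ee(s_r))$, where $s\in S$, have finite order in the torus $(\CC^\times)^r$.
A \emph{torsion coset} is a translate of a subtorus, possibly trivial, by a point of finite order.
By Laurent's theorem \cite{La84}, the torsion points of a subvariety lie on finitely many torsion cosets contained in it.
We need the quantitative version of Aliev and Smyth \cite[Theorem~1.1]{AS12}:
\emph{for $r\ge2$, a hypersurface in $(\CC^\times)^r$ defined by a nonzero complex polynomial of total degree $\Delta$ contains at most $c_1\Delta^{c_2}$ maximal torsion cosets, where $c_1$ and $c_2$ depend only on~$r$.}

After multiplication by a monomial, the trigonometric polynomial from Section~\ref{sec:aux} becomes a polynomial of total degree at most $2rT$ in $\ee(z_1),\dots,\ee(z_r)$.
Hence $S$ is covered by at most $c_1(2rT)^{c_2}$ torsion cosets, on each of which the polynomial vanishes identically.

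Consider one of these cosets.
Distinct characters of a torus are linearly independent, so two different monomials of the polynomial coincide on the underlying subtorus.
Write the difference of their exponents as $bl$, where $l\in\Z^r$ is primitive and $b$ is a positive integer.
Then $b\le2T$ and $\max_j|l_j|\le2T$.
The function $\ee(bl\cdot z)$ is constant on the coset, so the coset is covered by $b$ sets of the form
\begin{equation}
\{z:l\cdot z\equiv\text{const}\pmod1\}.
\label{sub}
\end{equation}

As $l$ is primitive, the real points of \eqref{sub} form a set $z^0+V\R^{r-1}+\Z^r$.
Here the columns of $V$ are any basis of the lattice $l^\perp\cap\Z^r$, and they form part of a basis of~$\Z^r$.
If $l_j\ne0$, this lattice contains the $r-1$ independent vectors $l_je_i-l_ie_j$ with $i\ne j$.
By \cite[Chapter~V, Lemma~8]{Ca59} we may therefore take the entries of $V$ to be at most $2rT$ in absolute value.
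The matrix $MV$ again satisfies \eqref{bal}, and its columns form part of a basis of~$\Z^d$.
It defines the family
\[
x^0+Mz^0+MV\R^{r-1}+\Z^d
\]
of dimension $r-1$ and size $2r^2TH$.

Let $N_r(H)$ be the largest number of points of $\cE$ in a family of dimension $r$ and size~$H$.
We have shown that $N_0(H)\le1$, that $N_1(H)\ll HD^3\log^2B$, and that
\[
N_r(H)\le2T\cdot c_1(2rT)^{c_2}\cdot N_{r-1}(2r^2TH)
\quad\text{for}\; 2\le r\le d-1,
\]
with $T$ bounded as in \eqref{degree}.
Induction on $r$ gives $N_r(H)\le(2HD\log B)^{\kappa_r}$, with exponents $\kappa_r$ depending only on $r$ and~$d$.
The whole of $\cE$ lies in one family of dimension $d-1$ and size~$d$, and \eqref{main} follows.

\section{Single values and infinite products}
\label{sec:ex}

To prove \eqref{single}, let $J$ be the number of integers $0<a<n$ with $\omega\,\Gamma(a/n)\in\Alg_D$.
Among the $J^d$ tuples $(a_1,\dots,a_d)$ of such integers, at least $J^d/n$ have the same sum modulo~$n$.
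For each of them,
\[
\omega^d\,\Gamma(a_1/n)\dotsb\Gamma(a_d/n)\in\Alg_{D^d}.
\]
All the signs are $+1$, so none of the points $(a_1/n,\dots,a_d/n)$ is degenerate.
Estimate \eqref{main} with $B=n$ now reads
\[
\frac{J^d}n\le(2D^d\log n)^{\kappa(d)},
\]
and \eqref{single} follows on taking the $d$th root.
Since $d$ is arbitrary, $J\le n^{o(1)}$ as $n\to\infty$, even if the degree $D$ is allowed to grow like~$n^{o(1)}$.

\medskip
For products with mixed signs we need to recognise degenerate points.
Assume that $\Phi(x+tm)$ is rational in $t$.
Replacing $m$ by $-m$ if necessary, we may also assume that some coordinate $m_i$ of $m\in\Z^d$ is positive.
At a sufficiently large negative $t$, the order of the pole of $\Phi(x+tm)$ equals
\[
\nu(t)=\sum_{\substack{i:\,m_i>0\\x_i+tm_i\in\Z}}\eps_i.
\]
The function $\nu$ is $1$-periodic and vanishes for all large negative $t$, so it vanishes identically.
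If $m_*$ denotes the least positive coordinate of $m$, then
\[
0=\sum_{t\in[0,1)}\nu(t)\,\ee(-m_*t)
=\sum_{i:\,m_i>0}\eps_i\sum_{k=0}^{m_i-1}\ee\biggl(\frac{m_*(x_i-k)}{m_i}\biggr)
=m_*\sum_{i:\,m_i=m_*}\eps_i\,\ee(x_i).
\]
When $\den x$ is a prime $n$, the numbers $\ee(a/n)$ with $0<a<n$ are linearly independent over~$\Q$.
Such a point is therefore degenerate only if $x_i=x_{i'}$ for two indices with opposite signs.

Now fix $j$ and consider the convergent products
\begin{equation}
\prod_{k=0}^\infty\frac{(nk+b_1)\dotsb(nk+b_j)}{(nk+a_1)\dotsb(nk+a_j)}
=\frac{\Gamma(a_1/n)\dotsb\Gamma(a_j/n)}{\Gamma(b_1/n)\dotsb\Gamma(b_j/n)},
\label{wallis}
\end{equation}
where $0<a_i,b_i<n$, the sums $\sum_ia_i$ and $\sum_ib_i$ are equal, and no $a_i$ coincides with any~$b_{i'}$.
For prime $n$ the corresponding points are non-degenerate.
By \eqref{main} with $d=2j$, $c=0$ and $\omega=D=1$, we conclude that
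\emph{for all but at most $(2\log B)^{\kappa(2j)}$ primes $n\le B$, every product \eqref{wallis} is irrational.}

\medskip
We close with the limits of these results.
A power of $D$ cannot be avoided in \eqref{main}, because $\Gamma(x)\Gamma(1-x)/\pi=1/\sin\pi x$ belongs to $\Alg_D$ whenever $\den x\le D$.
The left-hand side of \eqref{single} with $\omega=1$ is expected to be zero for every $D$, but our bound loses its force once $D$ is a fixed power of~$n$.
So, for algebraic values of unrestricted degree, we do not improve on the estimate $O(\sqrt n)$ recalled in Section~\ref{intro}.

\end{document}
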